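# The Levi problem for smoothly bounded domains in complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a relatively compact pseudoconvex domain with smooth boundary in an arbitrary complex surface is holomorphically convex, unless its boundary is Levi-flat with dense leaves and an invariant transverse measure, as in Grauert's counterexample. In particular, one strictly pseudoconvex boundary point makes the domain a modification of a Stein space. Diederich and Ohsawa proved this last statement in 1982 for real-analytic boundaries. As applications, we classify weakly complete surfaces without any analyticity assumption, and we show that a smooth Levi-flat hypersurface with nontrivial holonomy in a compact surface has 1-convex complement.

## 1. Introduction

Smooth means $C^\infty$. A *surface* is a connected complex manifold of dimension two, not necessarily compact or Kähler. A noncompact surface is called

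- *weakly complete* if it has a smooth plurisubharmonic (psh) exhaustion;
- *1-convex* if it has a smooth exhaustion that is strictly psh outside a compact set;
- *fibred* if it has a proper holomorphic map onto an open Riemann surface.

Fibred surfaces are holomorphically convex. By Grauert's theorem [G1], so are 1-convex surfaces, which are proper modifications of Stein spaces.

The Levi problem asks which pseudoconvex domains are holomorphically convex. Grauert found a pseudoconvex domain in a two-dimensional torus with only constant holomorphic functions (see [Na2]). Its boundary components are real 3-tori with irrational linear foliations.

**Definition.** A compact connected orientable real hypersurface is *of Grauert type* if it is Levi-flat, all its leaves are dense, and its foliation has a nonzero invariant transverse measure.

Such a measure has full support and no atoms, so the foliation has no holonomy.

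### Previous results

1. Diederich and Ohsawa [DO] proved holomorphic convexity for pseudoconvex domains in surfaces whose boundary is connected, **real-analytic** and somewhere strictly pseudoconvex. For smooth boundaries, Sibony [Si] and Mongodi–Tomassini [MT, §4.3] gave sufficient conditions, such as the absence of Levi currents on the boundary or the existence of a strictly psh function near it.
2. Canales González [C, Theorem 4.1] proved that a **real-analytic** Levi-flat hypersurface **without invariant transverse measure** in a compact surface has 1-convex complement. This hypothesis excludes compact leaves.
3. Mongodi, Slodkowski and Tomassini [MST] classified surfaces with a **real-analytic** psh exhaustion. Brunella [B2] showed that a weakly complete surface need not have one. The smooth case is left open in [MT], where it is treated under the assumption that the minimal kernel is the whole surface.

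### New results

**Theorem A.** *Let $\Omega\Subset M$ be a pseudoconvex domain with nonempty smooth boundary in a surface. If $\Omega$ is not 1-convex, then $\partial\Omega$ is Levi-flat without holonomy, and either $\Omega$ is fibred or every component of $\partial\Omega$ is of Grauert type.*

*In particular, $\Omega$ is holomorphically convex unless all its boundary components are of Grauert type.*

**Corollary B.**

1. *If such a domain has one strictly pseudoconvex boundary point, it is 1-convex.*
2. *Let $Y$ be a compact connected orientable smooth Levi-flat hypersurface in a compact surface $M$. If some leaf has nontrivial holonomy, every component of $M\setminus Y$ is 1-convex.*

Part 1 fails in higher dimensions [G2].

The *minimal kernel* $\Sigma_X$ of a weakly complete surface $X$ is the set of points at which no smooth psh exhaustion is strictly psh.

**Theorem C.** *Let $X$ be a noncompact surface with a smooth psh exhaustion $\phi$. Exactly one of the following holds.*

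- **(a)** *$X$ is a proper modification of a Stein space.*
- **(b)** *$X$ is fibred.*
- **(c)** *$\mathcal O(X)=\mathbb C$, and every component of every regular level of $\phi$ is of Grauert type.*

*In case (c), the complement of some compact set has one or two components, each carrying a proper pluriharmonic function onto an interval. Moreover $X$ then has a smooth psh exhaustion that is real-analytic outside a compact set.*

*In case (a), $\Sigma_X$ is the union of the compact analytic curves of $X$. Otherwise $\Sigma_X=X$.*

By Brunella's example, the exceptional compact set in (c) is necessary. We also answer [MT, Question 1]: a weakly complete surface contains no curve of Ueda's class $\gamma$ (Remark 3.3).

The recent preprint [R] proves that any psh exhaustion of a normal surface can be replaced by a smooth one. Hence Theorem C applies to every surface with a psh exhaustion. I have not seen the proofs in [R] and cannot exclude an overlap with Theorem C. Theorem A assumes no exhaustion, and nothing below uses [R].

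Grauert's example shows that the exception in Theorem A is needed. I do not prove that every domain with boundary of Grauert type fails to be holomorphically convex.

### Method

We try to correct $-\log(-\rho)$, where $\rho$ is a defining function, to a strictly psh function near the boundary. By duality, as in [Su, Si], the obstructions are harmonic measures carried by laminations in the boundary. There are three kinds.

- Compact leaves are handled by barriers, using Ueda's theory and the harmonic winding angle of Bedford–Fornæss [BF].
- Measures that are not holonomy invariant have the favourable curvature sign, by an entropy identity. The idea comes from Ledrappier [L] and Deroin–Kleptsyn [DK], and its link with convexity from [B1, C]. Our laminations need not lie in a foliation, so we give a direct proof.
- Diffuse invariant measures fill a whole boundary component, by the distortion argument of Denjoy, Schwartz and Sacksteder [Sa]. This step replaces real analyticity.

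## 2. Notation and quoted results

Until Section 8, $\Omega=\{\rho<0\}$ is as in Theorem A, with $d\rho\ne0$ on $Y=\partial\Omega$. A *compact curve* is a smooth compact connected complex curve.

Fix a Hermitian metric $\omega$. Put $d^c=i(\bar\partial-\partial)$, $\theta=d^c\rho|_Y$ and $H=\ker\theta$. Write $\mathcal Lf$ for the complex Hessian of $f$.

Near $Y$, let $L$ be a local unit $(1,0)$-field with $L\rho=0$. The following do not depend on the choice of $L$:
$$\Delta f=\mathcal Lf(L,L),\qquad \ell=\Delta\rho|_Y\ge0,\qquad W=\{\ell=0\}\subset Y .$$
The form $\theta\wedge d\theta$ is $\ell$ times a positive volume form on $Y$. On a complex disc in $Y$, the operator $\Delta$ is a positive multiple of the Laplacian of the disc.

We use the following results.

**(N)** (Nishino [Ni]; see [MT, §2.2.1].) A weakly complete surface containing uncountably many disjoint compact curves is fibred.

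**(U)** (Ueda [U, Theorems 1 and 3].) Let $C$ be a compact curve with holomorphically trivial normal bundle. Then $C$ has a neighbourhood $U$ such that either $C$ is the divisor of a holomorphic function on $U$, or $U\setminus C$ carries a smooth strictly psh function tending to $+\infty$ at $C$.

**(B)** (Bony [Bo, Théorème 2.1].) Let $S$ be a closed subset of a manifold and $V$ a smooth vector field. Suppose that $Vf(p)=0$ whenever $f$ is smooth and $f|_S$ has a local maximum at $p$. Then the flow of $V$ preserves $S$.

**(P)** (Standard.) The leaves of a nowhere zero closed 1-form on a closed connected manifold are all compact if its group of periods is discrete. Otherwise they are all dense.

## 3. A Dirichlet problem

The following integration by parts is familiar on Kähler manifolds. In dimension two it works for every Hermitian metric.

**Lemma 3.1.** *Let $\beta$ be a smooth closed real $(1,1)$-form with compact support in $\Omega$ and $\int\beta^2=0$. Every locally constant function on $Y$ extends to some $u\in C^\infty(\overline\Omega)$ with $dd^cu=\beta$. Moreover, $\ell=0$ at every point of $Y$ where $du\neq0$.*

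*Proof.* The operator $u\mapsto\omega\wedge dd^cu$ is elliptic and has no term of order zero. So we can solve $\omega\wedge(dd^cu-\beta)=0$ with the given boundary values.

The real $(1,1)$-form $\alpha=dd^cu-\beta$ has trace zero. Hence $\alpha^2\le0$, with equality only where $\alpha=0$. Write $du=k\,d\rho$ along $Y$. By Stokes' theorem,
$$0\ge\int_\Omega\alpha^2=\int_Yd^cu\wedge dd^cu=\int_Yk^2\,\theta\wedge d\theta\ge0 .$$
Thus $\alpha=0$ and $k^2\ell=0$. ∎

**Proposition 3.2.** *Suppose that $Y$ is disconnected, or that $\Omega$ contains a compact curve $C$ with $C^2=0$. Then $Y$ is Levi-flat without holonomy, and either $\Omega$ is fibred or every component of $Y$ is of Grauert type.*

*Proof.* In the first case, Lemma 3.1 gives a pluriharmonic $u$ equal to $0$ on one component of $Y$ and to $1$ on the others. Then $-\log u-\log(1-u)$ is a smooth psh exhaustion.

In the second case, let $s_C$ be the canonical section of $\mathcal O(C)$. Choose a metric on this bundle with $|s_C|=1$ outside a compact subset of $\Omega$. Then $dd^c\log|s_C|=2\pi[C]-\beta$, where $\beta$ has compact support and $\int\beta^2=4\pi^2C^2=0$. Adding the solution from Lemma 3.1 to $\log|s_C|$ gives a function $u$ with
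$$dd^cu=2\pi[C],\qquad u|_Y=0. \tag{1}$$
So $u<0$ in $\Omega$, and $-\log(1-e^{2u})$ is a smooth psh exhaustion.

In both cases Hopf's lemma gives $du\ne0$ on $Y$. Thus $Y$ is Levi-flat. Its foliation is defined by the closed form $d^cu|_Y$, so it has an invariant measure and no holonomy.

If the period group of $d^cu$ is dense on every component of $Y$, all components are of Grauert type by (P). If it is discrete on some component, it is also discrete on the nearby levels of $u$, because $d^cu$ is closed on a collar. These levels are unions of compact curves, and (N) applies. ∎

**Remark 3.3.** Let $C$ be a compact curve with $C^2=0$ in a weakly complete surface. Apply (1) on a component of a regular sublevel set containing $C$. Locally $u=\log|w_j|$ for holomorphic defining functions $w_j$ of $C$, and the ratios $w_j/w_k$ are constants of modulus one. So $C$ belongs to Ueda's class $\beta'$ or $\beta''$, never to class $\gamma$.

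## 4. The Hessian of $-\log(-\rho)$

Put $r=-\rho$. Near $Y$, fix a $(1,0)$-field $N$ with $N\rho=1$ and a smooth collar projection $\Pi$ onto $Y$. Write
$$\Delta\rho=\ell\circ\Pi+rb,\qquad q=\mathcal L\rho(L,N),\qquad \Theta=(b-|q|^2)|_Y .$$
The functions $b$ and $\Theta$ are smooth.

**Lemma 4.1.** *Let $f\in C^\infty(M)$ and $v=-\log r+f$.*

1. *Let $p\in Y$. If $\ell(p)>0$ or $(\Theta+\Delta f)(p)>0$, then $v$ is strictly psh in $\Omega$ near $p$.*
2. *For some constant $A>0$, the form $\mathcal Lv+A|\cdot|^2$ is positive definite in $\Omega$ near $Y$.*

*Proof.* We have $\mathcal Lv=r^{-1}\mathcal L\rho+r^{-2}|\partial\rho|^2+\mathcal Lf$. Its matrix in the frame $(L,rN)$ is
$$\begin{pmatrix}r^{-1}\ell\circ\Pi+b+\Delta f&q\\ \bar q&1\end{pmatrix}+O(r).$$
The Schur complement of the lower right entry is
$$r^{-1}\ell\circ\Pi+(\Theta+\Delta f)\circ\Pi+O(r).$$
Since $\ell\ge0$, this proves the first claim. Adding $A|\cdot|^2$ adds $A+O(r)$ to this expression, which proves the second. ∎

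**Lemma 4.2.** *Suppose that $\{w=0\}\subset Y$ in holomorphic coordinates $(z,w)$. Write $\rho_w(z,0)=e^{s+i\vartheta}$ with $s,\vartheta$ real. Then $\vartheta$ is harmonic, and $\Theta=-\Delta s$ on $\{w=0\}$.*

*Proof.* Put $\sigma=s+i\vartheta$, so that $\rho=2\operatorname{Re}(e^\sigma w)+O(|w|^2)$. Let $L'=\partial_z-(\rho_z/\rho_w)\partial_w$. Modulo $O(|w|^2)$,
$$\rho_z\equiv\sigma_ze^\sigma w+\overline{\sigma_{\bar z}e^\sigma w},\qquad \rho_{z\bar z}\equiv2\operatorname{Re}\big((\sigma_{z\bar z}+\sigma_z\sigma_{\bar z})e^\sigma w\big).$$
Also $\rho_{w\bar z}/\rho_w=\sigma_{\bar z}+O(|w|)$. Therefore
$$\mathcal L\rho(L',L')\equiv\rho_{z\bar z}-2\operatorname{Re}(\sigma_{\bar z}\rho_z)\equiv(s_{z\bar z}-|\sigma_{\bar z}|^2)\rho-2\vartheta_{z\bar z}\operatorname{Im}(e^\sigma w).$$
On $Y$ the left side is nonnegative, while $\operatorname{Im}(e^\sigma w)$ takes both signs and has size comparable to $|w|$. Hence $\vartheta_{z\bar z}=0$.

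On $\{w=0\}$ it follows that $|L'|^2b=|\sigma_{\bar z}|^2-s_{z\bar z}$. There we also have $|L'|^2|q|^2=|\rho_{z\bar w}/\rho_{\bar w}|^2=|\sigma_{\bar z}|^2$. Subtracting gives the formula for $\Theta$. ∎

## 5. Compact curves in the boundary

**Proposition 5.1.** *Suppose that $\Omega$ contains no compact curve of self-intersection zero, and let $C\subset Y$ be a compact curve. Then there are a smooth psh function $\psi_C\ge0$ on $\Omega$ and an open neighbourhood $U_C$ of $C$ such that $\mathcal L\psi_C\ge|\cdot|^2$ on $\Omega\cap U_C$.*

*Proof.* It suffices to find a neighbourhood $U$ of $C$ and a smooth psh function $\psi$ on $\Omega\cap U$ such that:

- $\psi\to+\infty$ at $C$;
- $\psi$ is bounded above outside each neighbourhood of $C$;
- $\mathcal L\psi\ge c|\cdot|^2$ near $C$, for some $c>0$.

Indeed, we may then take $\psi_C=\kappa(\psi)$, extended by zero. Here $\kappa$ is smooth and convex, vanishes below a large constant, and eventually has slope at least $1/c$.

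The form $\partial\rho$ is a nowhere zero smooth section of the conormal bundle of $C$. This bundle therefore has degree zero and is unitary flat. Choose charts $(z_j,w_j)$ in which $C=\{w_j=0\}$ and the ratios $dw_j/dw_k$ along $C$ are locally constant of modulus one. Along $C$ write
$$\partial\rho=e^{s+i\vartheta_j}dw_j .$$
The function $s$ is globally defined, and the differences $\vartheta_j-\vartheta_k$ are locally constant. By Lemma 4.2, the forms $\partial\vartheta_j$ define a holomorphic 1-form $\alpha$ on $C$.

*Case 1: $\alpha=0$.* The forms $e^{i\vartheta_j}dw_j$ trivialize the conormal bundle holomorphically, so (U) applies.

Suppose that $C$ is the divisor of a holomorphic function $F$. After multiplying $F$ by a constant, $\rho=2e^s\operatorname{Re}F+O(|F|^2)$. For small $\varepsilon>0$, the fibre $\{F=-\varepsilon\}$ near $C$ is then a compact curve in $\Omega$ with trivial normal bundle. This is excluded by hypothesis.

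Hence there is a strictly psh function on $U\setminus C$ tending to $+\infty$ at $C$. After shrinking $U$, its high levels are compact. Composing it with a convex function whose derivative grows fast enough gives $\psi$.

*Case 2: $\alpha\ne0$.* Using a partition of unity near $C$, put
$$\zeta=-\sum_j\chi_je^{i\vartheta_j(z_j)}w_j .$$
In each chart, $\zeta=-w\,e^{i\vartheta(z)+\eta}$, where $\eta$ is smooth and vanishes on $C$. Moreover $\rho=-2e^s\operatorname{Re}\zeta+O(|\zeta|^2)$. So for small $U$, the function $\zeta$ omits $(-\infty,0]$ on $\Omega\cap U$, and the principal logarithm $\log\zeta=x+iy$ is defined there.

Choose $f\in C^\infty(M)$ whose restriction to $C$ is strictly subharmonic at the finitely many zeros of $\alpha$. Put
$$\psi=x^2+y^2+\varepsilon f .$$
This function has the first two required properties.

Locally, up to constants, $x=\log|w|+\operatorname{Re}\eta$ and $y=\arg w+\vartheta+\operatorname{Im}\eta$. In the frame $(\partial_z,w\partial_w)$, the first derivatives and the complex Hessian of $\eta$ are $O(|w|)$. Since $\vartheta$ is harmonic, for $V=\xi\partial_z+\lambda w\partial_w$ we obtain
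$$\mathcal L\psi(V,V)=\tfrac12|\lambda|^2+\tfrac12|\lambda+2i\vartheta_z\xi|^2+\varepsilon f_{z\bar z}(z,0)|\xi|^2+O\big(|w\log|w||\big)\,(|\xi|^2+|\lambda|^2).$$
The first two terms sum to at least $\frac14|\lambda|^2+\frac12|\vartheta_z\xi|^2$. For small $\varepsilon>0$ we have $\frac12|\vartheta_z|^2+\varepsilon f_{z\bar z}>0$ on all of $C$. Hence, near $C$,
$$\mathcal L\psi(V,V)\ge c'(|\xi|^2+|\lambda|^2)\ge c|V|^2 .$$
Shrinking $U$ completes the proof. ∎

## 6. The rest of the boundary

This section proves the following statement.

**Proposition 6.1.** *Let $E\subset W$ be a compact set containing no compact curve. If no component of $Y$ is of Grauert type, there is $f\in C^\infty(M)$ with $\Theta+\Delta f>0$ on $E$.*

Call a finite positive measure $\mu$ on $E$ *harmonic* if $\int\Delta f\,d\mu=0$ for all smooth $f$.

Suppose that no $f$ as in the proposition exists. Then the affine space $\{\Theta+\Delta f\}$ misses the open cone of positive functions in $C(E)$. The Hahn–Banach theorem gives a harmonic probability measure with
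$$\int\Theta\,d\mu\le0. \tag{2}$$
The harmonic probability measures on $E$ form a compact convex set, on which this integral attains its minimum at an extreme point. So we may take $\mu$ **extremal**.

Put $S=\operatorname{supp}\mu$. We shall show that $S$ contains a component of $Y$ of Grauert type.

### 6.1. The support is a lamination

**Lemma 6.2.** *Near each point of $S$ there are holomorphic coordinates $(z,w)$ and a smooth chart*
$$\mathbb D\times I\to Y,\qquad (z,t)\mapsto(z,g(z,t)),$$
*where $\mathbb D$ is a disc and $I$ an interval, with the following properties. The set $S$ corresponds to $\mathbb D\times K$ with $K$ closed in $I$, and $g(\cdot,t)$ is holomorphic for $t\in K$.*

*Proof.* We first show that the flows of sections of $H$ preserve $S$. By (B), it suffices to exclude a smooth real $f$ such that $f|_S$ has a local maximum $f(p)=0$ and $Lf(p)\neq0$.

Given such an $f$, put $G(x)=e^{Af(x)}-1-|x-p|^2$ in a chart. For large $A$ and small $\delta$, on $S\cap\{|x-p|<2\delta\}$ we have $\Delta G>0$ and $G\le-|x-p|^2$. Let $\kappa$ be smooth and convex, zero on $(-\infty,-\delta^2/2]$, with $\kappa'(0)>0$. Multiply $\kappa(G)$ by a cutoff supported in the ball of radius $2\delta$ and equal to $1$ near the closed ball of radius $\delta$. The resulting function $\tilde G$ satisfies $\Delta\tilde G\ge0$ on $S$ and $\Delta\tilde G(p)>0$. This contradicts harmonicity.

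Now choose coordinates centred at $p\in S$ with $dz|_{H_p}$ invertible. Near $p$, the plane field $H$ is transverse to the fibres of the submersion $z|_Y$. Parametrize the fibre over $0$ by $t$, and lift the radii of a small disc tangentially to $H$. This gives a smooth chart, in which $S=\mathbb D\times K$ by invariance.

Fix $t\in K$. In polar coordinates $(\varrho,\upsilon)$, the pullback of $\theta$ to $\mathbb D\times\{t\}$ is $a\,d\upsilon$, with $a=0$ at $\varrho=0$. On $W$ we have $\theta\wedge d\theta=0$. Hence $d\theta=\theta\wedge\iota_\xi d\theta$ there, where $\xi$ is any smooth field with $\theta(\xi)=1$. So $a$ satisfies a homogeneous linear differential equation in $\varrho$, and $a=0$. The disc is tangent to $H$, hence complex. ∎

Call these charts *boxes*, and the discs $\mathbb D\times\{t\}$ with $t\in K$ *plaques*. The plaques join into leaves, none of which is compact. We take each box relatively compact in a larger one. Orient $t$ so that $\varphi=\log\theta(\partial_t)$ is defined. Then $\theta=e^\varphi dt$ at points of $S$.

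Disintegrate $\mu$ with respect to $t$, and test harmonicity on products $f_1(z)f_2(t)$. Weyl's lemma gives the usual local form
$$\mu=h(z,t)\,dA\,d\nu(t).$$
Here $dA$ is area on the plaques, $h(\cdot,t)$ is positive and harmonic with $h(0,t)=1$, and $\nu$ is a finite measure with support $K$. By Harnack's inequality in the larger box, $\log h$ and each of its $z$-derivatives are bounded.

Choose finitely many boxes $B_j$ meeting $S$, and compact product sets $Q_j\subset B_j$ whose interiors cover $S$. Objects attached to $B_j$ carry the index $j$.

**Lemma 6.3.** *The measures $\nu_j$ have no atoms, and $\Theta=-\Delta\varphi_j$ on the plaques.*

*Proof.* An atom would give a leaf $\Gamma$ with $\mu|_\Gamma=\tilde h\,dA$, where $\tilde h\ge0$ is harmonic and not identically zero. On the plaque of $B_j$ with label $t$ we have $\tilde h\le\mathrm{const}\cdot\nu_j(\{t\})$. So for each $\varepsilon>0$, only finitely many plaques meet $\{\tilde h\ge\varepsilon\}$. Thus $\tilde h$ tends to zero at infinity on the noncompact leaf $\Gamma$, contradicting the maximum principle.

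Consequently $K_j$ has no isolated points. For $t\in K_j$, the nowhere zero function $\partial_tg(\cdot,t)$ is therefore a locally uniform limit of holomorphic difference quotients, and so is holomorphic. Since $e^\varphi=2|\rho_w\,\partial_tg|$, the claim follows from Lemma 4.2, applied in the coordinates $(z,w-g(z,t))$. ∎

We record how the boxes overlap. A point $x_0\in S\cap Q_j\cap Q_k$ has a small product neighbourhood $\mathbb D'\times J\Subset B_j\cap B_k$, in the coordinates of $B_j$, for which the smooth *transition map*
$$\gamma(t)=t_k(z_j(x_0),t)$$
has positive derivative on $\overline J$. We have $\gamma(t)\in K_k$ if and only if $t\in K_j$. On $S\cap(\mathbb D'\times J)$,
$$t_k=\gamma(t_j),\qquad\gamma'(t_j)=e^{\varphi_j-\varphi_k},\qquad\gamma^*\nu_k=a\,\nu_j\ \text{ with }\ a(t_j)=h_j/h_k\ \text{ a.e.} \tag{3}$$
The second identity holds because $K_j$ has no isolated points. The third is uniqueness of disintegration.

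By compactness, we can fix finitely many such neighbourhoods and a number $\delta>0$ so that every $x\in S\cap Q_j\cap Q_k$ lies in one of them with $[t_j(x)-\delta,t_j(x)+\delta]\subset J$.

By (3), $L\varphi_j$ and $L\log h_j$ do not depend on $j$. In particular
$$\mathcal E=|L\log h_j|^2=-\Delta\log h_j$$
is defined $\mu$-almost everywhere on $S$.

### 6.2. An entropy identity

**Lemma 6.4.** *There is a constant $D\ge0$ such that $\int\mathcal E\,d\mu=D\int\Theta\,d\mu$.*

*Proof.* Put
$$\Lambda_j(t,\tau)=\int\frac{d\nu_j(s)}{1+e^{2\tau}(s-t)^2},\qquad m_j=\log\Lambda_j .$$
Then $-2\le\partial_\tau m_j\le0$. When $\tau$ is bounded below, we also have $\Lambda_j\ge ce^{-2\tau}$ for some $c>0$.

*Step 1.* We claim that on $S\cap Q_j\cap Q_k$,
$$\log\frac{h_j\,\Lambda_j(t_j,\tau+\varphi_j)}{h_k\,\Lambda_k(t_k,\tau+\varphi_k)} \tag{4}$$
is uniformly bounded for $\tau\ge0$, and tends to $0$ almost everywhere as $\tau\to\infty$.

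Fix a point, evaluate $\varphi_j,\varphi_k$ there, and write $t=t_j$. By (3),
$$\Lambda_k(t_k,\tau+\varphi_k)=\int_J\frac{a(s)\,d\nu_j(s)}{1+e^{2\tau+2\varphi_j}\big((\gamma(s)-\gamma(t))/\gamma'(t)\big)^2}+O(e^{-2\tau}),$$
$$\Lambda_j(t_j,\tau+\varphi_j)=\int_J\frac{d\nu_j(s)}{1+e^{2\tau+2\varphi_j}(s-t)^2}+O(e^{-2\tau}).$$
The two integrands are uniformly comparable. Together with the lower bound on $\Lambda_j$ and $\Lambda_k$, this proves boundedness.

By differentiation of measures, $\nu_j$-almost every $t$ is a $\nu_j$-Lebesgue point of $a$ and satisfies
$$\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\nu_j([t-\varepsilon,t+\varepsilon])>0.$$
For such $t$ we have $e^{2\tau}\Lambda_j(t,\tau)\to\infty$. So the error terms, and the contributions from outside any fixed neighbourhood of $t$, are $o(\Lambda_j)$.

On a small neighbourhood of $t$, the ratio of the two denominators is close to $1$, uniformly in $\tau$. The second kernel is a positive superposition of indicator functions of intervals centred at $t$. By the Lebesgue point property, inserting $a(s)$ therefore multiplies its integral by $a(t)+o(1)$. Since $a(t)=h_j/h_k$, the claim follows.

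*Step 2.* For $R\ge1$ put
$$D_j^R(t)=\frac{m_j(t,0)-m_j(t,R)}R\in[0,2],$$
$$F_j^R=\log h_j+\frac1R\int_0^Rm_j(t_j,\tau)\,d\tau-D_j^R(t_j)\,\varphi_j .$$
Since $\varphi_j$ is bounded and $m_j$ is Lipschitz in $\tau$, shifting the interval of integration gives
$$F_j^R=\frac1R\int_0^R\log\big(h_j\Lambda_j(t_j,\tau+\varphi_j)\big)\,d\tau+O(1/R).$$
By Step 1, $F_j^R-F_k^R\to0$ boundedly almost everywhere on $S\cap Q_j\cap Q_k$.

Boundedness of (4) also gives $m_j(t_j,\tau)-m_k(t_k,\tau)=O(1)$ there. Hence
$$D_j^R-D_k^R=O(1/R),\qquad L(F_j^R-F_k^R)=-(D_j^R-D_k^R)L\varphi_j=O(1/R).$$
Finally, Lemma 6.3 gives $\Delta F_j^R=-\mathcal E+D_j^R\Theta$ along the plaques.

*Step 3.* Choose smooth $\chi_j\ge0$, supported in the interior of $Q_j$, with $\sum\chi_j=1$ on $S$. Green's formula on each plaque gives $\int\Delta(\chi_jF_j^R)\,d\mu=0$. Expand and sum over $j$.

On $S$ we have $\sum L\chi_j=\sum\Delta\chi_j=0$. So the terms containing derivatives of the $\chi_j$ involve only the differences estimated in Step 2, and they tend to zero by dominated convergence. With $D^R=\sum\chi_jD_j^R$, we get
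$$\int\mathcal E\,d\mu=\lim_{R\to\infty}\int D^R\,\Theta\,d\mu .$$

Let $D$ be a weak-$*$ limit in $L^\infty(\mu)$ of a sequence $D^{R_n}$ with $R_n\to\infty$. Then $0\le D\le2$. On $Q_j$ the function $D$ depends only on $t_j$, since $D^R-D_j^R=O(1/R)$ there. Hence $D\mu$ and $(2-D)\mu$ are harmonic. By extremality of $\mu$, $D$ is constant. ∎

By (2) and Lemma 6.4, $\mathcal E=0$ almost everywhere. Hence $h_j=1$ almost everywhere, and (3) shows that **the transition maps preserve the measures $\nu_j$**.

### 6.3. The support has no gaps

**Lemma 6.5.** *The closure $Z$ of any leaf of $S$ is open in $Y$.*

*Proof.* The set $Z$ is a union of leaves. Write $Z\cap B_j=\mathbb D\times Z_j$, and call the components of $I_j\setminus Z_j$ *gaps*.

If $Z$ is not open, some gap has an endpoint in $Z_j$. Suppose it is a left endpoint; the other case is symmetric. Let $\Gamma$ be the corresponding leaf. Since transitions are increasing, the label of every plaque of $\Gamma$ is the left endpoint of a gap.

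Form a graph whose vertices are the plaques of the $Q_j$ lying in $\Gamma$, joined when they meet. It is connected. It is locally finite because there are finitely many transition maps, and infinite because $\Gamma$ is noncompact. So it contains an infinite simple path.

This path gives distinct pairs $(j_n,s_n)$ with $s_n\in Z_{j_n}$, and transition maps $\gamma_n$ defined on $[s_n-\delta,s_n+\delta]$, such that $\gamma_n(s_n)=s_{n+1}$. Let $J_n\subset I_{j_n}$ be the gap with left endpoint $s_n$. Distinct gaps in the same interval are disjoint, so $\sum|J_n|<\infty$. After discarding finitely many terms we have $|J_n|<\delta$ for all $n$, and then $\gamma_n(J_n)=J_{n+1}$.

Let $A$ bound $|(\log\gamma')'|$ for all the transition maps. Put
$$\varepsilon=\exp\Big(-2A\sum_n|J_n|\Big),\qquad V=[s_0-\varepsilon|J_0|,\,s_0],\qquad T_n=\gamma_{n-1}\circ\dots\circ\gamma_0 .$$
We claim that $T_n$ is defined on $V\cup J_0$ and that $|T_n(V)|\le|J_n|$.

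This is clear for $n=0$. Suppose it holds for all indices below $n$. Then $T_{n-1}(V\cup J_0)$ lies within $\delta$ of $s_{n-1}$, so $T_n$ is defined. By the chain rule, the oscillation of $\log T_n'$ on $V\cup J_0$ is at most $2A\sum_{i<n}|J_i|$. Hence
$$\frac{|T_n(V)|}{|J_n|}\le\varepsilon^{-1}\frac{|V|}{|J_0|}=1,$$
which proves the claim.

The interval $V\cup J_0$ is a neighbourhood of $s_0\in\operatorname{supp}\nu_{j_0}$, so it has positive mass. Its images under the $T_n$ have the same mass, and their lengths tend to zero. This is impossible for finitely many finite measures without atoms. ∎

Thus the closure of every leaf of $S$ is a component of $Y$. Such a component is Levi-flat, all its leaves are dense, and the $\nu_j$ define an invariant transverse measure on it. It is therefore of Grauert type. This contradiction proves Proposition 6.1. ∎

## 7. Proofs of Theorem A and Corollary B

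*Proof of Theorem A.* By Proposition 3.2, we may assume that $Y$ is connected and that $\Omega$ contains no compact curve of self-intersection zero. We may also assume that $Y$ is not of Grauert type. We must show that $\Omega$ is 1-convex.

For each compact curve $C\subset Y$, take $\psi_C$ and $U_C$ from Proposition 5.1. The set
$$E=W\setminus\bigcup_CU_C$$
is compact and contains no compact curve. Proposition 6.1 gives $f$ with $\Theta+\Delta f>0$ on $E$. Put $v=-\log(-\rho)+f$.

By Lemma 4.1(1), $v$ is strictly psh in $\Omega$ near every point of $Y\setminus\bigcup_C U_C$. By compactness, finitely many sets $U_{C_1},\dots,U_{C_n}$ cover the boundary points near which $v$ is not strictly psh. With $A$ as in Lemma 4.1(2), the function
$$v+A(\psi_{C_1}+\dots+\psi_{C_n})$$
is a smooth exhaustion of $\Omega$ that is strictly psh outside a compact set. ∎

*Proof of Corollary B.* Part 1 is immediate. For part 2, cut $M$ along $Y$ and attach outer collars copied from a tubular neighbourhood of $Y$. Each component of $M\setminus Y$ becomes a relatively compact pseudoconvex domain in a surface, bounded by one or two copies of $Y$. Its boundary has nontrivial holonomy, so it is 1-convex by Theorem A. ∎

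## 8. Proof of Theorem C

Put $\Xi=d\phi\wedge d^c\phi\wedge dd^c\phi\ge0$. Fix $p\in X$, chosen with $\Xi(p)>0$ if $\Xi\not\equiv0$. Take regular values $\phi(p)<c_0<c_1<\cdots$ tending to infinity. Let $\Omega_n$ be the component of $\{\phi<c_n\}$ containing $p$. These smoothly bounded pseudoconvex domains exhaust $X$.

**The case $\Xi\not\equiv0$.** By Stokes' theorem,
$$e^{2c_n}\int_{\partial\Omega_n}d^c\phi\wedge dd^c\phi=\int_{\Omega_n}(dd^ce^\phi)^2\ge2\int_{\Omega_n}e^{2\phi}\,\Xi>0 .$$
So $\partial\Omega_n$ has a strictly pseudoconvex point, and $\Omega_n$ is 1-convex by Corollary B.

The passage to the limit is classical. Let $R_n$ be the Remmert reduction of $\Omega_n$, a normal Stein surface. Since $\phi$ is constant on connected compact analytic sets, it descends to a continuous psh function on $R_{n+1}$, and $R_n$ is a component of one of its sublevel sets. Such components are Runge [Na1]. An increasing union of Stein spaces, each Runge in the next, is Stein [St]. Hence $X\to\bigcup R_n$ is a proper modification of a Stein space, which is case (a).

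**The case $\Xi\equiv0$.** Assume that $X$ is not fibred. The following local argument is that of [MT, §4.1].

Let $Y_0$ be a component of a regular level, and take a product neighbourhood of $Y_0$ made of level sets. There $\mathcal L\phi$ is semipositive and vanishes on $\ker\partial\phi$. Hence
$$dd^c\phi=m\,d\phi\wedge d^c\phi$$
for a smooth function $m$. So on each of these levels, $d^c\phi$ is a closed form defining the Levi foliation. By (P) and (N), the levels are of Grauert type.

By the maximum principle, a continuous psh function is constant on a compact hypersurface with dense complex leaves. In particular $\mathcal O(X)=\mathbb C$, and we are in case (c). The three cases are clearly mutually exclusive.

Differentiating the last identity gives $dm\wedge d\phi\wedge d^c\phi=0$. So $m$ is constant on leaves, and hence is a smooth function of $\phi$. Solving $\lambda''+m\lambda'=0$ with $\lambda'>0$ gives a pluriharmonic function $\chi=\lambda(\phi)$ near $Y_0$, which we normalize to vanish on $Y_0$. Any pluriharmonic function on a one-sided collar of $Y_0$ is constant on the levels, so it is an affine function of $\chi$.

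**The ends in case (c).** Let $G\Subset X$ be a smoothly bounded pseudoconvex domain having $Y_0$ as a boundary component. By Lemma 3.1, every locally constant function on $\partial G$ extends pluriharmonically to $G$. Near $Y_0$ all these extensions are affine in $\chi$. By unique continuation, $\partial G$ has at most two components. If it has two, then $\chi$ extends pluriharmonically to $G$, with constant values on each.

In particular $\partial\Omega_0$ has at most two components. Let $Y_0$ be one of them, and for $n\ge1$ let $G_n$ be the component of $\Omega_n\setminus\overline{\Omega_0}$ adjacent to $Y_0$. Its boundary is Levi-flat. By the maximum principle for $\phi$, this boundary includes a component $Y_n$ of $\partial\Omega_n$. So $\partial G_n=Y_0\cup Y_n$, and $\chi$ extends to $G_\infty=\bigcup G_n$, with a constant value $b_n$ on $Y_n$.

The maximum principle gives $0<\chi<b_n$ on $G_n$ and $\chi\ge b_n$ on $G_\infty\setminus G_n$. Hence $\chi:G_\infty\to(0,b)$ is proper and onto, where $b=\sup b_n\le\infty$. The one or two sets $G_\infty$ are the components of $X\setminus\overline{\Omega_0}$.

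On each of them, compose $\chi$ with a smooth convex function that vanishes near $0$, is real-analytic near $b$, and tends to $+\infty$ at $b$. Extending by zero gives a smooth psh exhaustion that is real-analytic outside a compact set.

**The minimal kernel.** In cases (b) and (c), the first part of the proof shows that every smooth psh exhaustion has $\Xi\equiv0$. Such a function is nowhere strictly psh, so $\Sigma_X=X$.

In case (a), the pullback of a strictly psh exhaustion of the Stein space is strictly psh off the compact analytic curves. No psh function is strictly psh at a point of such a curve. ∎

## References

[BF] E. Bedford, J. E. Fornæss, *Domains with pseudoconvex neighborhood systems*, Invent. Math. 47 (1978).

[Bo] J.-M. Bony, *Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés*, Ann. Inst. Fourier 19 (1969).

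[B1] M. Brunella, *On the dynamics of codimension one holomorphic foliations with ample normal bundle*, Indiana Univ. Math. J. 57 (2008).

[B2] M. Brunella, *On Kähler surfaces with semipositive Ricci curvature*, Riv. Mat. Univ. Parma 1 (2010).

[C] C. Canales González, *Levi-flat hypersurfaces and their complement in complex surfaces*, Ann. Inst. Fourier 67 (2017); arXiv:1609.07808.

[DK] B. Deroin, V. Kleptsyn, *Random conformal dynamical systems*, Geom. Funct. Anal. 17 (2007).

[DO] K. Diederich, T. Ohsawa, *A Levi problem on two-dimensional complex manifolds*, Math. Ann. 261 (1982).

[G1] H. Grauert, *On Levi's problem and the imbedding of real-analytic manifolds*, Ann. of Math. 68 (1958).

[G2] H. Grauert, *Bemerkenswerte pseudokonvexe Mannigfaltigkeiten*, Math. Z. 81 (1963).

[L] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, Lecture Notes in Math. 1186 (1986).

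[MST] S. Mongodi, Z. Slodkowski, G. Tomassini, *Weakly complete complex surfaces*, Indiana Univ. Math. J. 67 (2018); arXiv:1504.07215.

[MT] S. Mongodi, G. Tomassini, *Minimal kernels and compact analytic objects in complex surfaces*, arXiv:1904.04059.

[Na1] R. Narasimhan, *The Levi problem for complex spaces II*, Math. Ann. 146 (1962).

[Na2] R. Narasimhan, *The Levi problem in the theory of functions of several complex variables*, Proc. ICM Stockholm (1962).

[Ni] T. Nishino, *L'existence d'une fonction analytique sur une variété analytique complexe à deux dimensions*, Publ. RIMS 18 (1982).

[R] *Regularity of plurisubharmonic exhaustions and related problems*, arXiv:2612.09791.

[Sa] R. Sacksteder, *Foliations and pseudogroups*, Amer. J. Math. 87 (1965).

[Si] N. Sibony, *Levi problem in complex manifolds*, Math. Ann. 371 (2018); arXiv:1610.07768.

[St] K. Stein, *Überlagerungen holomorph-vollständiger komplexer Räume*, Arch. Math. 7 (1956).

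[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976).

[U] T. Ueda, *On the neighborhood of a compact complex curve with topologically trivial normal bundle*, J. Math. Kyoto Univ. 22 (1983).
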